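\documentclass[11pt]{amsart}
\usepackage{amsthm}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\GL}{GL}

\title[Directional entropy, Kakutani equivalence]{Directional Entropy and the Rigidity of Kakutani Equivalence for $\mathbb Z^d$ Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Kakutani equivalence, directional entropy, toral automorphisms, cellular automata, rank one actions}
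\subjclass[2020]{37A20, 37A35, 37A15, 37B15}

\begin{document}
\maketitle

\section{Introduction}

For single transformations, Kakutani equivalence is a coarse relation. All rank one transformations lie in one class, the zero entropy loosely Bernoulli class, and all Bernoulli shifts of finite entropy lie in another \cite{ORW}. In particular, the relation cannot tell one ergodic toral automorphism from another. Katok \cite{Ka}, Feldman and Nadler \cite{FN}, and del Junco and Rudolph \cite{dJR} carried the notion over to higher dimensions. Informally, two $\Z^d$ actions are Kakutani equivalent if their orbits can be matched in a way that looks linear on a large scale. Much of the classical theory survives (see \cite{HB}), and Johnson and \c Sahin proved that a rank one $\Z^d$ action is loosely Bernoulli if its towers are rectangles of bounded eccentricity \cite{JS}. Robinson and \c Sahin \cite{RS} raised the question whether any rank one action with rectangular towers fails to be loosely Bernoulli. They showed that eccentricity does affect another invariant, Milnor's directional entropy \cite{Mil}.

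We show that for $d\ge2$ directional entropy is an obstruction to Kakutani equivalence, and that it can remove all of the freedom that the relation has in dimension one. Our main result, Theorem~\ref{main}, concerns mixing actions whose directional entropies are bounded away from zero and whose nearby orbits separate like the orbits of a linear representation. It says that \emph{every Kakutani equivalence between two such actions is an isomorphism}, up to an automorphism of $\Z^d$ and a displacement along orbits. The theorem covers all mixing actions by automorphisms of tori and nilmanifolds, with no assumption of hyperbolicity or semisimplicity. It covers the $\times2,\times3$ system and Ledrappier's example. No algebraic structure is needed, and it also covers the space-time shift of every bipermutive cellular automaton.

For tori we obtain a complete classification. Two mixing $\Z^d$ actions by toral automorphisms, $d\ge2$, are Kakutani equivalent if and only if the two groups of integer matrices are conjugate over $\Z$. The same is true of integrable orbit equivalence. Thus Belinskaya's theorem \cite{Be}, which fails for general $\Z^d$ actions \cite{FF}, holds among these actions.

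We also answer the question of Robinson and \c Sahin, and find that the hypothesis of Johnson and \c Sahin is sharp. Any F\o lner sequence of rectangles with unbounded eccentricity, however slow its growth, has a subsequence that carries a rank one action which is not loosely Bernoulli (Theorem~\ref{rankone}).

The closest earlier results on rigidity are of two kinds. For higher rank algebraic actions, measurable \emph{isomorphisms} are known to be affine by work of Katok, Katok and Schmidt \cite{KKS}, Kitchens and Schmidt \cite{KiS}, and Einsiedler and Lindenstrauss \cite{EL}. \emph{H\"older} time changes of the standard Anosov actions are trivial by work of Katok and Spatzier \cite{KS1}. Neither result applies to a Kakutani equivalence, whose cocycle is only measurable. For unipotent flows, Lindenstrauss and Wei \cite{LW} proved that Kakutani equivalence implies isomorphism outside the loosely Kronecker case, and Kanigowski, Kunde, Vinhage and Wei have taken up unipotent actions of higher rank \cite{KKVW}. In those systems orbits diverge polynomially. Ours diverge exponentially, and in the toral case each nontrivial element of the action is Bernoulli.

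The idea of the proof is as follows. Positive entropy in one direction yields pairs of points that are asymptotic in both actions at once; here we adapt an argument of Blanchard, Host and Ruette \cite{BHR}. In each action, the pair stays close over a region of $\Z^d$ with nearly flat faces. We use directional entropy again to show that the equivalence carries the boundary of one region to the boundary of the other, with bounded error at most points. A component of the cocycle is therefore bounded along each face, and mixing forces it to be cohomologous to a homomorphism. The use of such critical directions goes back to Katok and Spatzier \cite{KS2}.

Section~\ref{s:basic} fixes notation and collects the facts we need about Kakutani equivalence. Section~\ref{s:linear} introduces our class of actions, gives examples, and states a theorem that rules out approximate periodicity, whose proof is postponed to Section~\ref{s:last}. Section~\ref{s:main} contains the rigidity theorem, and Section~\ref{s:rank} treats rank one actions.

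\section{Basic definitions and a review of Kakutani equivalence}\label{s:basic}

\subsection{Actions and directional entropy}

Throughout, $d\ge2$, and $T$ and $S$ are free ergodic measure preserving $\Z^d$ actions on Lebesgue probability spaces $(X,\mu)$ and $(Y,\nu)$. We discard invariant null sets without comment. The letter $C$ denotes constants that may change from line to line.

For $v\in\Z^d\setminus\{0\}$, Milnor's directional entropy in the direction $v$ is $h(T^v)/|v|$. We say that $T$ has \emph{uniformly positive directional entropy} if, for some $h_0>0$,
\begin{equation}\label{upe}
h(T^v)\ge h_0|v|\qquad\text{for all }v\in\Z^d.
\end{equation}

\subsection{Kakutani equivalence}

If $\phi$ takes $T$-orbits into $S$-orbits, its \emph{cocycle} $c_\phi$ is defined by $\phi(T^vx)=S^{c_\phi(v,x)}\phi(x)$.

\begin{defn}\label{d:kak}
Let $M\in\GL_d(\R)$, and let $A\subseteq X$ and $B\subseteq Y$ have positive measure. An \emph{$M$-equivalence} is an isomorphism $\phi_0:A\to B$ of the normalized measure spaces such that two points of $A$ share a $T$-orbit exactly when their images share an $S$-orbit, and
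\begin{equation}\label{asym}
\sup\{|c_{\phi_0}(v,x)-Mv|:x,T^vx\in A\}=o(|v|)\qquad\text{as }|v|\to\infty.
\end{equation}
We call $T$ and $S$ \emph{Kakutani equivalent} if there is an $M$-equivalence for some $M$.
\end{defn}

In \cite{dJR} one asks, for each $\eps$, that $|c_{\phi_0}(v,x)-Mv|<\eps|v|$ whenever $v$ is long and $x,T^vx$ lie in a set of measure greater than $1-\eps$. Intersecting a sequence of these sets gives (\ref{asym}), so our results apply to equivalences in that sense. The next lemma, which is essentially known (compare \cite{Au}), shows that they also apply to integrable orbit equivalence.

\begin{lem}\label{integrable}
Let $\phi:X\to Y$ be an orbit equivalence such that $c_\phi(v,\cdot)$ and $c_{\phi^{-1}}(v,\cdot)$ are integrable for all $v$. Then $\phi$ restricts to an $M$-equivalence for some $M$.
\end{lem}

\begin{proof}
Put $Mv=\int c_\phi(v,x)\,d\mu$ and $f=c_\phi-M$. Let $f_n(v,x)$ be the average of $f(v,T^ux)$ over $u\in[0,n)^d$. Then $f_n$ is a cocycle cohomologous to $f$, and $g_n=\sum_i|f_n(e_i,\cdot)|$ tends to $0$ in $L^1$. The pointwise Poincar\'e inequality (see \cite{Ha}), applied on an orbit, gives
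\[
|f_n(v,x)|\le C|v|\big(g_n^*(x)+g_n^*(T^vx)\big),
\]
where $g_n^*$ is the ergodic maximal function over balls. By the maximal inequality, there is a set of measure close to $1$ on which $g_n^*\to0$ uniformly along a subsequence, and on which each transfer function is bounded. On this set (\ref{asym}) holds. The same argument gives a matrix $M'$ for $\phi^{-1}$, and composing the two estimates gives $M'M=I$.
\end{proof}

It is convenient to replace $\phi_0$ by maps whose cocycles are controlled everywhere. Similar reductions appear in \cite{dJR} and \cite{LW}.

\begin{lem}\label{straight}
Let $\phi_0$ be an $M$-equivalence. There is $C_0=C_0(M)$ such that for every $\eps>0$ there are measurable maps $\phi:X\to Y$ and $\psi:Y\to X$, which match orbits as $\phi_0$ and $\phi_0^{-1}$ do, and satisfy
\begin{gather}
|c_\phi(v,x)-Mv|\le\eps|v|+C_0,\qquad |c_\psi(v,y)-M^{-1}v|\le\eps|v|+C_0,\label{lip}\\
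\psi\phi x\in\{T^ux:|u|\le C_0\},\qquad \phi\psi y\in\{S^uy:|u|\le C_0\}.\label{inverse}
\end{gather}
\end{lem}

\begin{proof}
Let $\eps'$ be small. By (\ref{asym}) and freeness, there is $A'\subseteq A$ of positive measure whose return times are so long that $|c_{\phi_0}(v,x)-Mv|\le\eps'|v|$ whenever $x,T^vx\in A'$. For $x\in A'$ and $u\in\R^d$ put $\Theta_x(u)=Mu+f(u)$, where $f$ is given by McShane's extension formula
\begin{equation}\label{mcshane}
f_i(u)=\inf\{(c_{\phi_0}(v,x)-Mv)_i+\eps'|u-v|:T^vx\in A'\}.
\end{equation}
If $\eps'$ is small enough, $\Theta_x$ is a homeomorphism of $\R^d$, and both $\Theta_x-M$ and $\Theta_x^{-1}-M^{-1}$ have Lipschitz constant at most $\min(\eps,1)$. If $T^vx\in A'$, then $\Theta_{T^vx}(u)=\Theta_x(u+v)-c_{\phi_0}(v,x)$. Hence the formulas
\[
\phi(T^ux)=S^{\lfloor\Theta_x(u)\rfloor}\phi_0x,\qquad
\psi(S^u\phi_0x)=T^{\lfloor\Theta_x^{-1}(u)\rfloor}x\qquad(x\in A',\ u\in\Z^d)
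\]
are consistent, and they define maps with the required properties.
\end{proof}

By (\ref{inverse}), the maps $v\mapsto c_\phi(v,x)$ and $v\mapsto c_\psi(v,y)$ are boundedly many-to-one. The cocycles $c_\phi$ obtained for different $\eps$ are cohomologous, because the maps $\phi$ match orbits in the same way.

\subsection{Cocycles of mixing actions}

The following is a variant of the tightness criterion of Aaronson and Weiss \cite{AW}.

\begin{lem}\label{cobound}
Let $T$ be mixing, and let $g$ be a real cocycle for $T$ that is not cohomologous to a homomorphism $\Z^d\to\R$. Then $\mu\{x:|g(v,x)|\le D\}\to0$ as $|v|\to\infty$, for every $D$.
\end{lem}

\begin{proof}
We may assume that $T$ acts continuously on a compact metric space. Suppose the conclusion fails along a sequence $v_i\to\infty$. The distribution of $(x,T^{v_i}x,g(v_i,x))$ is invariant under the maps
\[
(x,x',s)\mapsto(T^ux,\ T^ux',\ s+g(u,x')-g(u,x)).
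\]
A subsequence converges vaguely to a nonzero finite measure $\lambda$. Since the first two marginals are always $\mu$, approximating $g(u,\cdot)$ in measure by continuous functions shows that $\lambda$ is invariant too. By mixing, its projection to $X\times X$ is at most $\mu\times\mu$, so by ergodicity it is a multiple of $\mu\times\mu$. Let $b(x,x')$ be the least median of the conditional measure of $\lambda$ over $(x,x')$. Then
\[
g(u,x')-g(u,x)=b(T^ux,T^ux')-b(x,x').
\]
The function $b(x,x')+b(x',x'')-b(x,x'')$ is invariant under $T\times T\times T$, and hence constant. Fixing a typical $x''$ gives $b(x,x')=\beta(x')-\beta(x)+\text{const}$. Therefore $g(u,x)-\beta(T^ux)+\beta(x)$ does not depend on $x$, which is a contradiction.
\end{proof}

\section{Linear divergence}\label{s:linear}

Let $\rho$ be a continuous representation of $\R^d$ on a finite dimensional real vector space $V$, with all eigenvalues real and positive. Then $V=\bigoplus V_\chi$, where the \emph{weights} $\chi$ are linear functionals on $\R^d$, and $\rho(v)$ acts on $V_\chi$ as $e^{\chi(v)}$ times a unipotent matrix. The entries of this matrix and of its inverse are polynomials in $v$. We put a norm on each $V_\chi$ and let $|z|=\max|z_\chi|$. The \emph{weights of $z$} are those $\chi$ with $z_\chi\ne0$.

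\begin{defn}\label{d:ld}
A $\Z^d$ action $T$ by homeomorphisms of a compact metric space $X$ has \emph{linear divergence} if there are a representation $\rho$ as above and constants $C\ge1$, $\delta_0>0$ such that the following hold.
\begin{enumerate}
\item For $0<r<1$, the space $X$ is a union of at most $Cr^{-C}$ sets of diameter at most $r$.
\item If $\dist(x,x')\le\delta_0$, there is $z\in V$ with $|z|\le1$ such that
\begin{equation}\label{ld}
C^{-1}|\rho(v)z|^{C}\le\dist(T^vx,T^vx')\le C|\rho(v)z|^{1/C}
\end{equation}
for all $v\in\Z^d$ with $|\rho(v)z|\le1$.
\end{enumerate}
We call $(T,\mu)$ \emph{admissible} if $T$ has linear divergence and $\mu$ is a mixing invariant measure with uniformly positive directional entropy.
\end{defn}

We record two consequences of the definition. The first is that, with a larger constant $C$,
\begin{equation}\label{holder}
\dist(T^vx,T^vx')\le Ce^{C|v|}\dist(x,x')^{1/C}\qquad\text{for all }v,x,x'.
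\end{equation}
We call the second \emph{persistence}. Let $0=v_0,v_1,\dots$ be a path in $\Z^d$ with bounded steps. If all the distances $\dist(T^{v_i}x,T^{v_i}x')$ are below a threshold depending only on the step size, then the vector $z$ in (2) satisfies $|\rho(v_i)z|\le1$ for all $i$. Indeed, if this holds for $i$, then (\ref{ld}) makes $|\rho(v_i)z|$ so small that it holds for $i+1$.

\begin{example}\label{e:torus}
\emph{Every mixing action by automorphisms of a torus, or of the solenoid dual to $\Z[1/m]^n$, is admissible for Haar measure.}

The space is $(\R^n\times\prod_{p\mid m}\Q_p^n)/\Z[1/m]^n$, with $m=1$ for a torus, and the action is given by commuting matrices $\alpha^v$. Nearby points differ by a small vector $\zeta$, and their images are at distance $\|\alpha^v\zeta\|$ whenever this number is small. On $\R^n$, the Jordan decomposition writes $\alpha$ as the commuting product of a bounded representation and a representation with positive eigenvalues. The latter extends to $\R^d$ by taking logarithms. Each $\Q_p^n$ is a sum of invariant subspaces on which $\|\alpha^v\zeta\|\asymp e^{\chi(v)}\|\zeta\|$, since commuting $p$-adic unipotent matrices generate a bounded group. We add one real coordinate of weight $\chi$ for each such subspace. Then $\|\alpha^v\zeta\|\asymp|\rho(v)z|$ for a suitable $z$, and multiplying $z$ by a fixed constant gives (\ref{ld}).

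By Yuzvinskii's formula (see \cite{LiW}), $h(\alpha^v)=\sum m_\chi\max(\chi(v),0)$, where $m_\chi>0$ and $\sum m_\chi\chi=0$. So (\ref{upe}) holds provided the weights span $(\R^d)^*$. If they did not, they would all be bounded on an infinite set of $v\in\Z^d$. A joint eigenvalue of the matrices $\alpha^v$ would have bounded height on this set, and so would take some value twice. Then some $\alpha^v$ with $v\ne0$ would have the eigenvalue $1$, contrary to mixing.

Mixing actions by automorphisms of a nilmanifold are admissible as well. One takes $\zeta$ in the Lie algebra, and (\ref{upe}) is inherited from the toral factor.
\end{example}

\begin{example}\label{e:ca}
\emph{The space-time shift of a bipermutive cellular automaton is admissible for the uniform measure.}

Here $X$ consists of the arrays over an alphabet of size $k\ge2$ that satisfy $x_{i,j+1}=f(x_{i,j},\dots,x_{i+r,j})$, where $r\ge1$ and $f$ is a bijection in each of its two outer variables. Each row has the uniform Bernoulli distribution, and $X$ has the usual metric. It suffices to check admissibility on a subgroup of finite index, so by grouping cells in blocks of $r$ we may assume $r=1$. Then any two of $x_{i,j}$, $x_{i+1,j}$, $x_{i,j+1}$ determine the third. Ledrappier's example is the case of addition mod $2$.

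Let $\chi_1=-i$, $\chi_2=-j$ and $\chi_3=i+j$, and consider the triangles $\{\chi_l\le t_l,\ l=1,2,3\}$ with $t_l\in\Z\cup\{\infty\}$. The pattern on a finite triangle is freely determined by any one side, which gives (1). If $x$ and $x'$ agree near $0$, take a maximal triangle around $0$ on which they agree. Agreement at one site of the row adjacent to a side would spread along that row. So $x$ and $x'$ differ at every site of these rows. This gives (\ref{ld}) with $\rho=\operatorname{diag}(e^{\chi_l})$ and $z=(e^{-t_l})$.

Given the pattern on a triangle, an adjacent row has $k$ equally likely fillings, distinguished by any one of its sites. So symbols at sites with distinct values of $\chi_l$, all greater than $t$, are uniform and independent given the half plane $\{\chi_l\le t\}$. In particular, a triangle outside this half plane is independent of it. Every $v$ has $\chi_l(v)\ge|v|/C$ for some $l$. Mixing follows, and so does $h(T^v)\ge\chi_l(v)\log k$.
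\end{example}

We will need to know that a typical orbit of an admissible action is not approximately periodic, even after a distortion. Fix parameters $J,C_1,\delta,\eta$. A \emph{self-matching} of $x$ with \emph{displacement} $w\in\Z^d$ and \emph{center} $u_*$ is a map $\pi$ from the ball $\Omega=\{v\in\Z^d:|v-u_*|\le10J|w|\}$ to $\Z^d$ such that
\begin{enumerate}
\item[(M1)] $|\pi v-v-w|\le|w|/2$ for all $v\in\Omega$;
\item[(M2)] $|(\pi v-v)-(\pi v'-v')|\le|v-v'|/J+C_1$ for all $v,v'\in\Omega$;
\item[(M3)] $\dist(T^vx,T^{\pi v}x)\le\delta$ for all but $\eta|\Omega|$ points $v\in\Omega$.
\end{enumerate}

\begin{thm}\label{nomatch}
Let $(T,\mu)$ be admissible. For every $C_1$ there are $J,\delta,\eta>0$ with the following property. For every $\Lambda$ and almost every $x$, only finitely many $w$ are displacements of self-matchings of $x$ with $|u_*|\le\Lambda|w|$.
\end{thm}

We prove this in Section~\ref{s:last}.

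\section{Directional entropy and rigidity}\label{s:main}

We can now state the rigidity theorem.

\begin{thm}\label{main}
Let $(T,\mu)$ and $(S,\nu)$ be admissible $\Z^d$ actions, $d\ge2$, and let $\phi_0:A\to B$ be an $M$-equivalence between them. Then $M\in\GL_d(\Z)$, and there is a measure preserving isomorphism $\Phi:X\to Y$ such that
\[
\Phi\circ T^v=S^{Mv}\circ\Phi\qquad\text{for all }v\in\Z^d,
\]
and $\Phi x$ lies on the orbit of $\phi_0x$ for almost every $x\in A$.
\end{thm}

\begin{cor}\label{tori}
Let $\alpha$ and $\beta$ be mixing $\Z^d$ actions, $d\ge2$, by automorphisms of $\mathbb T^n$ and $\mathbb T^{n'}$. The following are equivalent.
\begin{enumerate}
\item The actions are Kakutani equivalent.
\item The actions are integrably orbit equivalent.
\item We have $n=n'$, and $\alpha(\Z^d)$ and $\beta(\Z^d)$ are conjugate subgroups of $\GL_n(\Z)$.
\end{enumerate}
Every equivalence in {\rm(1)} or {\rm(2)} is an affine map followed by a displacement along orbits.
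\end{cor}

\begin{proof}
Clearly (3) implies (2), and (2) implies (1) by Lemma~\ref{integrable}. Given (1), Example~\ref{e:torus} and Theorem~\ref{main} provide $\Phi$. A measurable conjugacy between $\Z^d$ actions by toral automorphisms is almost everywhere affine when one of the actions contains a copy of $\Z^2$ whose nontrivial elements are ergodic \cite[\S5]{KKS} (see also \cite{EL}). The linear part of $\Phi$ gives (3).
\end{proof}

Similarly, the invertible extensions of $\times2,\times3$ and $\times2,\times5$ are not Kakutani equivalent, since only the first has an element of entropy $\log3$. Their directional entropy functions, however, agree after a real linear change of variable.

\medskip
\noindent{\bf Comment.} Mixing cannot be omitted. The actions $(i,j)\mapsto\alpha_1^i\times\alpha_2^j$, where $\alpha_1$ and $\alpha_2$ are ergodic toral automorphisms, satisfy the other hypotheses. They are all Kakutani equivalent, by the one dimensional theory applied to each factor.

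\subsection{Stable pairs}

For the rest of this section we assume the hypotheses of Theorem~\ref{main}. Let $(\rho,V)$ and $(\sigma,W)$ be the representations for $T$ and $S$. Fix $a\in\Z^d$ that is \emph{regular}, meaning that no nonzero weight of $\rho$ vanishes at $a$ and no nonzero weight of $\sigma$ vanishes at $Ma$. We specify $a$ further in Section~\ref{s:proof}. Take $\phi$ and $\psi$ from Lemma~\ref{straight}, with $\eps$ small in terms of $a$, $M$ and the two actions, and write $c=c_\phi$.

Let $V^-$ be the sum of the $V_\chi$ with $\chi(a)<0$, and let $W^-$ be the sum of the $W_\chi$ with $\chi(Ma)<0$. There is $\theta>0$ such that for all small $\eps$, all $z\in V^-$ and $z'\in W^-$, and all lattice points $v$ of the cone $\cK=\{v:|v-ta|\le\theta t\text{ for some }t\ge0\}$,
\begin{equation}\label{contract}
|\rho(v)z|\le Ce^{-\theta|v|}|z|,\qquad|\sigma(c(v,x))z'|\le Ce^{-\theta|v|}|z'|.
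\end{equation}
The corresponding estimates hold for $\psi$ on a cone around $Ma$.

A \emph{stable pair} in $X$ is a triple $(x,x',z)$, with $z\in V^-\setminus\{0\}$, such that (\ref{ld}) holds whenever $|\rho(v)z|\le1$. Stable pairs $(y,y',z')$ in $Y$ are defined in the same way, using $W^-$. We say the two are \emph{linked} by $\phi$ if $y=\phi x$ and $y'$ lies on the orbit of $\phi x'$. This relation is preserved when the first pair is moved by $v$ and the second by $c(v,x)$. By (\ref{inverse}), pairs linked by $\phi$ are also linked by $\psi$, after the pair in $X$ is moved by a bounded amount.

We may assume that every point is recurrent under every $T^b$. Then for $b\ne0$,
\begin{equation}\label{recur}
\text{if $x'=T^ux$ and $\dist(T^{nb}x,T^{nb}x')\to0$, then $x'=x$,}
\end{equation}
as one sees by letting $T^{nb}x$ tend to $x$ along a subsequence. We assume the same for $S$.

\begin{lem}\label{compare}
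There are sets $K\subseteq X$ of measure arbitrarily close to $1$ with the following property. For every $D$ there is $D'$ such that if $(x,x',z)$ and $(y,y',z')$ are linked by $\phi$, if $x,x'\in K$, and if $e^{-D}\le|z|\le1$, then $|z'|\ge e^{-D'}$. The same holds for $\psi$, with $X$ and $Y$ exchanged.
\end{lem}

\begin{proof}
Apply Theorem~\ref{nomatch} to $S$ with $C_1=3C_0$ to obtain $J,\delta,\eta$. Let $\Lambda$ be large in terms of $J$, $\theta$, $a$ and $M$. None of these numbers depends on $\eps$, so we may assume that $\eps\Lambda$ is as small as we like. Let $K_0$ be a compact set on which $\phi$ is continuous, with $\mu(X\setminus K_0)$ small in terms of $\eta$ and $\Lambda$. By the theorems of Lusin and Egorov there is a compact set $K$, of measure as close to $1$ as we wish, such that
\begin{itemize}
\item $\phi$ is continuous on $K$;
\item the ergodic averages of $1_{K_0}$ over balls converge uniformly on $K$;
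\item the self-matchings of the points $\phi x$, $x\in K$, with $|u_*|\le\Lambda|Ma||w|$ have uniformly bounded displacements $w$.
\end{itemize}

Consider linked pairs with $x,x'\in K$ and $|z|,|z'|\le1$, and write $y'=S^w\phi x'$. We claim that $|w|$ is bounded. Suppose it is large, and let $\Omega$ be the ball of radius $10J|w|$ about $\Lambda|w|Ma$. For $n\in\Omega$ define $v=v(n)$ by $\psi S^n\phi x'=T^vx'$, so that $|c(v,x')-n|\le C_0$, and put
\[
\pi n=n+w+c(v,x)-c(v,x').
\]
By (\ref{lip}) and the choice of $\Lambda$ and $\eps$, the point $v$ lies in $\cK$, its length is comparable to $\Lambda|w|$, and $\pi$ satisfies (M1) and (M2). The map $n\mapsto v(n)$ is boundedly many-to-one. So for all but $\eta|\Omega|$ values of $n$, both $T^vx$ and $T^vx'$ lie in $K_0$. For such $n$, (\ref{contract}) and the uniform continuity of $\phi$ on $K_0$ give
\[
S^{c(v,x')}\phi x'=\phi T^vx'\approx\phi T^vx=S^{c(v,x)}y\approx S^{c(v,x)}y'=S^{c(v,x)+w}\phi x',
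\]
with errors that tend to $0$ uniformly as $|w|\to\infty$. Moving both ends by the bounded vector $n-c(v,x')$ gives (M3). Thus $\pi$ is a self-matching of $\phi x'$ with displacement $w$, and the claim follows from the choice of $K$.

If the lemma failed, there would be a sequence of such linked pairs with $e^{-D}\le|z_k|\le1$ and $z_k'\to0$. Pass to a subsequence on which $w$ is constant, $x_k\to x$ and $x_k'\to x'$. Since $\dist(y_k,y_k')\to0$, we get $\phi x=S^w\phi x'$, so $x'$ lies on the orbit of $x$. By (\ref{ld}) we have $x\ne x'$. By (\ref{ld}) and (\ref{contract}), the two points are asymptotic along any lattice direction in $\cK$. This contradicts (\ref{recur}).

We have not used that $a$ is a lattice vector, so the same proof applies to $\psi$ and the direction $Ma$.
\end{proof}

\subsection{The geometry of the boundary}

A stable pair is close together on the region where $|\rho(v)z|$ is small. If $\rho$ is diagonalizable, this region is a polyhedron. In general its faces are bent by logarithmic terms, but these terms come from a fixed countable list.

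Let $\chi\ne0$ be a weight. A \emph{$\chi$-slab} is a sequence of sets
\[
\Sigma_N=\{v\in\Z^d:|v|\le EN,\ |\chi(v)+k\log N+j\log\log N|\le E\},
\]
where $k,j\ge0$ and $E\ge d\|\chi\|+1$ are integers. There are countably many slabs, and $|\Sigma_N|\asymp N^{d-1}$. In particular $|\Sigma_N|\to\infty$, and this is where we use $d\ge2$.

\begin{lem}\label{flat}
Let $\chi\ne0$, let $z\in V_\chi\setminus\{0\}$, and let $D,\gamma>0$. There is a $\chi$-slab such that for all large $N$, all but $\gamma N^{d-1}$ of the points $v\in\Z^d$ with $|v|\le DN$ and $\big|\log|\rho(v)z|\big|\le D$ lie in $\Sigma_N$.
\end{lem}

\begin{proof}
Choose $b$ with $\chi(b)=1$, and write $v=u+sb$ with $u\in\ker\chi$. Then $\rho(v)z=e^se^{sH}Q(u)$, where $H$ is nilpotent and $Q(u)=\rho(u)z$ is a polynomial. Unipotent matrices and their inverses grow polynomially. Hence the points in question have $s=O(\log N)$, and only boundedly many of them have $u$ in a given unit ball.

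Let $k$ be the degree of $Q$. If $k=0$, then $s$ is bounded and we are done. Otherwise let $Q_k$ be the top homogeneous part of $Q$, and let $j$ be the largest integer with $H^jQ_k\not\equiv0$. The zero set of $H^jQ_k$ is a closed null set. After discarding $\gamma N^{d-1}$ points, we may therefore assume that $|H^jQ_k(u/N)|$ is bounded below. Then
\[
|e^{sH}Q(u)|=N^k\big(|e^{sH}Q_k(u/N)|+o(1)\big)\asymp N^k(1+|s|)^j.
\]
So $s+k\log N+j\log(1+|s|)$ is bounded. It follows that $|s|\asymp\log N$, and that $s+k\log N+j\log\log N$ is bounded.
\end{proof}

Let $\ell$ be a linear functional on $\R^d$. If $\ell\circ c$ is cohomologous to a homomorphism, then that homomorphism is $\ell\circ M$. This follows from (\ref{lip}), since the cohomology class of $c$ does not depend on $\eps$. Define
\[
L=\{\ell\circ M:\ell\circ c\text{ is cohomologous to }\ell\circ M\}.
\]
This is a subspace of $(\R^d)^*$ that depends only on $\phi_0$. Our goal is to show that it is the whole space.

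\begin{prop}\label{weights}
There is an invariant set $X_1$ of full measure such that if $(x,x',z)$ is linked to a stable pair in $Y$, and $x,x'\in X_1$, then every weight of $z$ lies in $L$.
\end{prop}

\begin{proof}
We first define $X_1$. Take sets $K_i\subseteq X$ and $K_i'\subseteq Y$ from Lemma~\ref{compare}, with measures tending to $1$. The following limits hold in measure as $N\to\infty$.

(a) For every slab and every $i$, the proportion of $v\in\Sigma_N$ with $T^vx\notin K_i$ tends to $1-\mu(K_i)$. The same holds for $S$ and $K_i'$. Indeed, by mixing, the variance of an average over a finite subset of $\Z^d$ tends to $0$ as its cardinality tends to infinity.

(b) Let $\chi\notin L$ be a weight of $\rho$, and let $\chi'\ne0$ be a weight of $\sigma$. For every $\chi$-slab and every integer $D$, the proportion of pairs $v_1,v_2\in\Sigma_N$ with
\[
|\chi'(c(v_1,x))-\chi'(c(v_2,x))|\le D
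\]
tends to $0$. To see this, note that the left side has the distribution of $|\chi'(c(v_1-v_2,\cdot))|$. If $\chi'\circ c$ is not cohomologous to a homomorphism, Lemma~\ref{cobound} applies. Otherwise $\chi'\circ M\in L$, so $\chi'\circ M$ is not proportional to $\chi$. Then $|\chi'(M(v_1-v_2))|$ is large for most pairs, while the coboundary term is bounded in probability.

There are countably many statements here, so they all hold almost everywhere along one subsequence $\cN$. Let $X_1$ consist of the points $x$ for which they hold along $\cN$ at every point of the orbits of $x$ and $\phi x$.

Now let $(x,x',z)$ be linked to $(y,y',z')$, with $x,x'\in X_1$. Write $c(v)=c(v,x)$ and
\[
p(v)=\log|\rho(v)z|,\qquad q(v)=\log|\sigma(c(v))z'|.
\]
Both functions have bounded increments. By (\ref{contract}), for $t\ge0$,
\begin{equation}\label{slope}
p(v+ta)\le p(v)-\theta t+C,\qquad q(v+ta)\le q(v)-\theta t+C.
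\end{equation}
The cone on which all weights of $z$ are nonpositive has $a$ in its interior. Each weight of $z$ is a nonnegative combination of those weights of $z$ that define facets of this cone. So it is enough to show that a weight $\chi$ defining a facet lies in $L$. Suppose that it does not.

Let $O\subseteq\ker\chi$ be a closed $(d-1)$-dimensional ball in the relative interior of the facet. The weights of $z$ that are not proportional to $\chi$ are strictly negative on $O$. The number of lattice lines parallel to $a$ that meet $NO$ is comparable to $N^{d-1}$. By (\ref{slope}), there is a constant $D$ such that each of these lines contains lattice points $v$ and $v'$ with
\[
-D\le p(v)\le0,\qquad-D\le q(v')\le0,\qquad|v|,|c(v')|\le DN.
\]
Since $p=O(\log N)$ on $NO$, the point $v$ is within $O(\log N)$ of $NO$. So for large $N$, the largest component of $\rho(v)z$ has a weight proportional to $\chi$.

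Apply Lemma~\ref{flat} to the components of $z$ and of $z'$, and recall that $c$ is boundedly many-to-one. We obtain finitely many slabs such that, for at least three quarters of the lines, $v$ lies in a slab for a multiple of $\chi$, and $c(v')$ lies in a slab for a weight of $z'$. These slabs have $O(N^{d-1})$ points. By (a), we can therefore fix $i$ so large that for all large $N\in\cN$, at least half of the lines satisfy in addition
\[
T^vx,\ T^vx'\in K_i,\qquad S^{c(v')}y,\ S^{c(v')}y'\in K_i'.
\]
On such a line, Lemma~\ref{compare} for $\phi$ bounds $q(v)$ from below, and Lemma~\ref{compare} for $\psi$ bounds $p(v')$ from below. By (\ref{slope}), $|v-v'|$ is then bounded, independently of the line and of $N$. So $c(v)$ is within a bounded distance of one of the slabs for $z'$.

By the pigeonhole principle, there are a slab $(\Sigma_N)$ for a multiple of $\chi$, and a weight $\chi'$ of $z'$, with the following property. For infinitely many $N\in\cN$, the values $\chi'(c(v))$ lie in an interval of bounded length for a fixed positive proportion of $v\in\Sigma_N$. This contradicts (b).
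\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{s:proof}

Suppose that $L\ne(\R^d)^*$. Then some unit vector is annihilated by $L$. Given $\kappa>0$, choose a regular $a\in\Z^d$ whose direction is so close to this vector that
\begin{equation}\label{slow}
|\chi(a)|\le\kappa|a|\qquad\text{for every weight $\chi$ of $\rho$ in $L$.}
\end{equation}
Then choose $\eps$, $\phi$ and $\psi$ as above, and put $U=T^a$. We will show that the entropy of $U$ is too small.

Let $\cQ$ be a finite partition whose atoms have null boundaries, with $h(U,\cQ)\ge h_0|a|/2$. Let $\cP_k$ be a finite partition such that each atom and its image under $\phi$ have diameter less than $1/k$, and $c(a,\cdot)$ is constant on each atom. For a partition $\cP$ write $\cP_{[n,\infty)}=\bigvee_{i\ge n}U^{-i}\cP$. We use a standard fact about finite partitions \cite[Chapter 18]{Gl}: if $\cQ\le\cR$, then
\[
\lim_{n\to\infty}H\big(\cQ\mid\cR_{[1,\infty)}\vee\cP_{[n,\infty)}\big)=H\big(\cQ\mid\cR_{[1,\infty)}\big).
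\]
Apply it inductively, with $\cR=\cQ\vee U^{-n_1}\cP_1\vee\dots\vee U^{-n_k}\cP_k$ and $\cP=\cP_{k+1}$. We obtain integers $n_k$ such that the $\sigma$-algebra
\[
\cF=\cQ_{[0,\infty)}\vee\bigvee_k(\cP_k)_{[n_k,\infty)}
\]
satisfies $H(\cQ\mid U^{-1}\cF)\ge h_0|a|/4$. Since $\cF\supseteq\cQ\vee U^{-1}\cF$, the chain rule gives
\begin{equation}\label{lower}
H\Big(\bigvee_{j=1}^nU^j\cQ\Bigm|\cF\Big)\ge\frac{h_0|a|n}{4}.
\end{equation}

Let $x\ne x'$ be points of $X_1$ in the same atom of $\cF$. Then $\dist(U^nx,U^nx')$ and $\dist(\phi U^nx,\phi U^nx')$ tend to $0$ uniformly over all such pairs, and $c(na,x')-c(na,x)$ is eventually a constant $w$. Put $y=\phi x$ and $y'=S^w\phi x'$. Then
\[
\dist(S^{c(na,x)}y,S^{c(na,x)}y')\to0.
\]
Fix a large time $m$, the same for all pairs, and apply Definition~\ref{d:ld} and persistence from that time on. We obtain vectors $z$ and $z'$ that satisfy (\ref{ld}) for $(x,x')$ and $(y,y')$, with
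\[
|\rho(ma)z|\le1,\qquad\rho(na)z\to0,\qquad\sigma(c(na,x))z'\to0.
\]
A nonzero orbit of a unipotent group stays away from $0$. Since $a$ is regular and $\eps$ is small, it follows that $z\in V^-$ and $z'\in W^-$. We have $z\ne0$ because $x\ne x'$. Also $z'\ne0$, since $y=y'$ would contradict (\ref{recur}). So we have linked stable pairs. By Proposition~\ref{weights}, all weights of $z$ satisfy (\ref{slow}).

Let $\cD_n$ be a partition of $X$ into at most $e^{C_3\kappa|a|n}$ sets of diameter at most $e^{-C_2\kappa|a|n}$. Here $C_2$ and $C_3$ are large constants that depend only on $T$, and $n$ is large. Suppose that $U^mx$ and $U^mx'$ also lie in the same atom of $\cD_n$. Then (\ref{ld}) gives $|\rho(ma)z|\le Ce^{-2\kappa|a|n}$. By (\ref{slow}) and (\ref{ld}),
\[
\dist(U^{-j}x,U^{-j}x')\le\delta_n\qquad(1\le j\le n),
\]
where $\delta_n\to0$ does not depend on the pair.

Let $\beta_n$ be the measure of the set of points within $\delta_n$ of an atom of $\cQ$ other than their own. Then $\beta_n\to0$. A set of diameter at most $\delta_n$ that meets two atoms of $\cQ$ consists of such points. Hence $H(U^j\cQ\mid\cF\vee U^{-m}\cD_n)\le\beta_n\log|\cQ|$ for $1\le j\le n$, and
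\[
H\Big(\bigvee_{j=1}^nU^j\cQ\Bigm|\cF\Big)\le C_3\kappa|a|n+n\beta_n\log|\cQ|.
\]
For $\kappa<h_0/(4C_3)$ this contradicts (\ref{lower}). Therefore $L=(\R^d)^*$.

We now have a measurable $b:X\to\R^d$ with
\[
c(v,x)=Mv+b(T^vx)-b(x).
\]
Since $c$ takes values in $\Z^d$, each $e^{2\pi ib_j}$ is an eigenfunction of $T$. By mixing, $b$ is constant modulo $\Z^d$ and $M$ is an integer matrix. We may thus assume that $b$ takes values in $\Z^d$.

Put $\Phi x=S^{-b(x)}\phi x$. Then $\Phi T^v=S^{Mv}\Phi$, and $\Phi$ is injective and matches orbits as $\phi_0$ does. The set $\Phi(X)$ is invariant under the subgroup $M\Z^d$, and its translates by coset representatives partition $Y$. Since $S$ is mixing, there is only one coset. So $M\in\GL_d(\Z)$ and $\Phi$ is a bijection. Finally, $\Phi_*\mu$ and $\nu$ are ergodic $S$-invariant measures with the same invariant null sets, so they are equal.\qed

\section{Growth conditions and the loosely Bernoulli property}\label{s:rank}

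Let $\{R_k\}$ be a F\o lner sequence of rectangles in $\Z^d$, with shortest sides $s_k\to\infty$ and longest sides $\ell_k$. The \emph{eccentricity} of $R_k$ is $\ell_k/s_k$. An action is \emph{rank one along} $\{R_k\}$ if it has Rohlin towers of shapes $R_k$ whose partitions into levels converge to the partition into points. Such an action has entropy zero.

We recall the definition of the loosely Bernoulli property from \cite{JS}. Let $\cP$ be a finite partition and let $B_n=[0,n)^d$. An \emph{$\eps$-matching} of $x$ and $x'$ on $B_n$ is an injection $\pi:G\to B_n$, where $G\subseteq B_n$ and $|G|>(1-\eps)|B_n|$, such that
\[
\cP(T^ux)=\cP(T^{\pi u}x'),\qquad|\pi u-\pi v-(u-v)|\le\eps|u-v|\qquad(u,v\in G).
\]
A zero entropy action is \emph{loosely Bernoulli} if for all $\cP$ and $\eps$, and all large $n$, there is a set of measure greater than $1-\eps$ any two points of which have an $\eps$-matching on $B_n$. By the equivalence theorem, such an action is Kakutani equivalent to the dyadic odometer, the translation action of $\Z^d$ on $\Z_2^d$ (see \cite{FN}, \cite{HB}, \cite{JS}). Directional entropy gives a first obstruction.

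\begin{prop}\label{lbzero}
If $T$ is Kakutani equivalent to the dyadic odometer, then $h(T^v)=0$ for all $v\in\Z^d$.
\end{prop}

\begin{proof}
Take $\phi$ from Lemma~\ref{straight}. By (\ref{inverse}), it is injective on the atoms of a finite partition $\cQ$. Let $\cP_k$ be the join of $\cQ$ with the partition by the value of $\phi x$ modulo $2^k$. These partitions increase to the partition into points. Since $\phi T^vx=\phi x+c_\phi(v,x)$, and $c_\phi(v,\cdot)$ takes finitely many values,
\[
h(T^v,\cP_k)\le H(T^{-v}\cP_k\mid\cP_k)\le H(c_\phi(v,\cdot)\mid\cP_k)+H(T^{-v}\cQ\mid\cP_k)\to0.\qedhere
\]
\end{proof}

Rudolph \cite{Ru} constructed a rank one $\Z^2$ action with rectangular towers and a Bernoulli generator. By Proposition~\ref{lbzero}, it is not loosely Bernoulli. This argument requires very eccentric towers, since all directional entropies vanish when $(\log\ell_k)/s_k\to0$ \cite{RS}. The true threshold is much lower.

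\begin{thm}\label{rankone}
Let $\{R_k\}$ be a F\o lner sequence of rectangles in $\Z^d$. Every action that is rank one along a subsequence of $\{R_k\}$ is loosely Bernoulli if and only if $\sup_k\ell_k/s_k<\infty$.
\end{thm}

Sufficiency is the theorem of \cite{JS}. For necessity we use Ornstein's random spacers \cite{Or}. We make them negligible compared with the long side of a tower, but large compared with its short side.

\subsection{The construction}

Suppose the eccentricity is unbounded. After passing to a subsequence, translating and permuting coordinates, we may assume that $R_k$ has its lowest corner at $0$, its shortest side in direction $e_1$ and its longest side in direction $e_d$. Put $m_k=\lfloor\min(\sqrt{s_k\ell_k},s_k^2)\rfloor$. Passing to a further subsequence, we may assume that $s_1$ is large and
\[
m_k/\ell_k\le2^{-k},\qquad\log(m_k/s_k)\ge2^k,\qquad s_{k+1}\ge\ell_k^4.
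\]
In this section, constants depend only on $d$.

Lengthen $R_k$ by $m_k$ in direction $e_d$, and tile $\Z^d$ by a grid of these longer rectangles. Call those lying in $[0,m_{k+1})^d$ \emph{slots}. In each slot place one copy of $R_k$, shifted in direction $e_d$ by an \emph{offset} in $[0,m_k)$. Repeat this pattern with period $m_{k+1}$ in every direction. The copies of $R_k$ that lie inside $R_{k+1}$ cover all but a fraction $C2^{-k}$ of it. Cutting and stacking according to these copies therefore defines a probability preserving action $T$ that is rank one along $\{R_k\}$. Its $k$th tower has measure at least $1-C2^{-k}$.

The \emph{phase} of a site in a copy of $R_k$ is its last coordinate within that copy, taken modulo $m_k$. Two sites are \emph{$k$-aligned} if both lie in copies of $R_k$ and their phases differ by at most $s_k$ in $\Z/m_k\Z$. We use the same terms for points of the $k$th tower. Put $J_k=\lfloor\sqrt{s_{k+1}}\rfloor$, so that $J_ks_k\le s_{k+1}^{3/4}$.

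\begin{lem}\label{offsets}
There are a constant $C_4$ and a choice of offsets with the following property. For $0\le j<J_k$ let $v_j=v_0+2js_ke_1$, and let the sites $v_j'$ satisfy $|v'_{j+1}-v'_j-2s_ke_1|\le s_k$. Suppose the last coordinates of $v_0$ and $v_0'$ differ by at least $s_{k+1}/2$ in $\Z/m_{k+1}\Z$. Then $v_j$ and $v_j'$ are $k$-aligned for at most $C_42^{-k}J_k$ values of $j$.
\end{lem}

\begin{proof}
Choose the offsets in one period independently and uniformly. By periodicity we may assume $v_0,v_0'\in[0,m_{k+1})^d$. The \emph{type} of the two sequences records $v_0$ and, for each $j$, the cube of the grid $s_k\Z^d$ that contains $v_j'$ and the slot, if any, that contains $v_j'$. Each cube meets boundedly many slots and has boundedly many possible successors. Since $m_{k+1}\le s_{k+1}^2$, there are at most $m_{k+1}^{2d}C^{J_k}\le(2C)^{J_k}$ types.

Fix a type. Modulo the period, the slots containing the $v_j$ are distinct, because slots have width $s_k$ in direction $e_1$. They are also distinct from the slots containing the $v_i'$, because $s_{k+1}/2-J_ks_k>\ell_k+m_k$. Condition on the offsets in the latter slots. Alignment at $j$, for any sequences of this type, confines the offset in the slot of $v_j$ to a given set of at most $5s_k$ values. So the probability that the conclusion fails for this type is at most
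\[
2^{J_k}(5s_k/m_k)^{C_42^{-k}J_k}\le(2e^{-C_4/6})^{J_k}.
\]
For large $C_4$, the sum over all types is less than $1$.
\end{proof}

\subsection{Proof of Theorem~\ref{rankone}}

Choose the offsets by Lemma~\ref{offsets}. Let $Z_k$ be the set of points that lie outside tower $k+1$, or at a level within $3J_ks_k$ of the complement of $R_{k+1}$. Then $\sum\mu(Z_k)<\infty$. Fix a small $\gamma>0$ and then a large $k_0$, and let $\cP$ be the partition given by tower $k_0$. Let $K$ be large and put $n=\lfloor s_K^{7/8}\rfloor$. With probability greater than $1/2$, two independent points $x$ and $x'$ satisfy the following.
\begin{enumerate}
\item[(a)] We have $\sum_{k\ge k_0-1}|\{u:|u|\le4dn,\ T^ux\in Z_k\text{ or }T^ux'\in Z_k\}|\le\gamma|B_n|$.
\item[(b)] The points $T^ux$ and $T^{u'}x'$ are not $K$-aligned for any $|u|,|u'|\le4dn$.
\end{enumerate}
Indeed, (a) follows from Markov's inequality. For (b), note that $n/s_K\to0$ and $s_K/m_K\to0$. So with probability tending to $1$, both points lie in tower $K$, farther than $4dn$ from its boundary, and their phases differ by more than $2s_K$.

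Suppose $T$ is loosely Bernoulli. Then some such pair has an $\eps$-matching $\pi$ on $B_n$ with $\eps=1/(4d)$. Extending $\pi$ as in (\ref{mcshane}) and rounding, we may assume that it is defined on $\Z^d$ and satisfies
\[
|\pi u-\pi v-(u-v)|\le|u-v|/4+\sqrt d.
\]
Then $\pi$ is boundedly many-to-one, and $|\pi u|\le4dn$ on $B_n$. Let $E_k$ be the set of $u\in\Z^d$ for which $T^ux$ and $T^{\pi u}x'$ are $k$-aligned. A matched site $u$ belongs to $E_{k_0}$ if $T^ux$ lies in tower $k_0$. So by (a) and (b),
\begin{equation}\label{ends}
|E_{k_0}\cap B_n|\ge(1-\eps-\gamma)|B_n|,\qquad E_K\cap B_n=\emptyset.
\end{equation}

Let $k_0\le k<K$. Suppose that $T^ux,T^{\pi u}x'\notin Z_k$, and put $u_j=u+2js_ke_1$ for $0\le j<J_k$. The levels $v_j$ and $v_j'$ of $T^{u_j}x$ and $T^{\pi u_j}x'$ in tower $k+1$ have the increments required in Lemma~\ref{offsets}. If some $u_j$ is not in $E_{k+1}$, then the last coordinates of $v_0$ and $v_0'$ differ by at least $s_{k+1}-J_ks_k\ge s_{k+1}/2$ in $\Z/m_{k+1}\Z$, and the lemma applies. So in every case, at most $C_42^{-k}J_k$ of the $u_j$ lie in $E_k\setminus E_{k+1}$. Averaging over $u\in B_n$, summing over $k$ and using (a), we get
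\[
\frac{|(E_{k_0}\setminus E_K)\cap B_n|}{|B_n|}\le C\gamma+\sum_{k=k_0}^{K-1}\Big(C_42^{-k}+\frac{2J_ks_k}{n}\Big).
\]
The right side is less than $1/2$ when $\gamma$ is small and $k_0$ and $K$ are large. This contradicts (\ref{ends}).\qed

\section{The proof of Theorem~\ref{nomatch}}\label{s:last}

We first show that following an orbit along any path requires information proportional to the distance between the ends of the path. We then show that a self-matching yields a path along which much less information suffices. In this section, constants denoted by $C$ depend only on $(T,\mu)$. Let $\delta_1$ be the persistence threshold for nearest neighbor paths.

\begin{lem}\label{paths}
There are sets $G\subseteq X$ of measure arbitrarily close to $1$ such that the following holds for all sufficiently long $v$. Let $\Gamma$ be a nearest neighbor path from $0$ to $v$. If $F\subseteq G$ is measurable and $T^uF$ has diameter at most $\delta_1$ for all $u\in\Gamma$, then $\mu(F)\le e^{-h_0|v|/4}$.
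\end{lem}

\begin{proof}
Let $\kappa>0$ be small, and choose finitely many $b\in\Z^d$ whose directions are $\kappa$-dense in the sphere. Each $T^b$ is ergodic, and has finite entropy by (\ref{holder}) and Definition~\ref{d:ld}(1). By the local entropy theorem of Brin and Katok \cite{BK}, together with (\ref{upe}), there are $\delta_2>0$ and a set $G$ of measure close to $1$ such that
\begin{equation}\label{bk}
\mu\{x':\dist(T^{jb}x,T^{jb}x')\le\delta_2\text{ for }0\le j\le n\}\le e^{-h_0n|b|/2}
\end{equation}
for all $x\in G$, all these $b$, and all $n$ beyond a fixed bound.

Given a long $v$, choose $b$ and $n$ with $|nb-v|\le2\kappa|v|$. Put $r=e^{-C_5\kappa|v|}$, where $C_5$ is a large constant. Split $F$ into at most $Cr^{-C}$ pieces such that each piece and its image under $T^v$ have diameter at most $r$. Let $x$ and $x'$ lie in one piece, and let $z$ be their vector. By persistence along $\Gamma$ we have $|\rho(v)z|\le1$, so (\ref{ld}) gives $|z|,|\rho(v)z|\le Cr^{1/C}$. Estimating each component $z_\chi$ from the end of the segment $[0,v]$ at which $\chi$ is larger, we find
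\[
|\rho(u)z|\le C|v|^Ce^{C\kappa|v|}r^{1/C}
\]
for all $u$ within $2\kappa|v|$ of this segment. If $C_5$ is large enough, independently of $\kappa$, the right side tends to $0$. So each piece lies in one of the sets in (\ref{bk}). Hence $\mu(F)\le Ce^{CC_5\kappa|v|}e^{-h_0(1-2\kappa)|v|/2}$, which is enough when $\kappa$ is small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nomatch}]
Let $J\ge2$ be an integer, to be fixed at the end. Choose $\tau$ large, with $\tau\ge JC_1$ and $\tau\ge J\log\tau$. By (\ref{holder}), there is $r=e^{-C\tau}$ such that points within $3r$ of each other stay within $\delta_1$ under all $T^v$ with $|v|\le9\tau$. Fix a partition $\cD$ of $X$ into at most $e^{C\tau}$ sets of diameter at most $r$, and put $\delta=r/J$. Given $\Lambda$, take $G$ from Lemma~\ref{paths} with measure very close to $1$. By the ergodic theorem, the following then holds for almost every $x$ and all long $w$: in every ball of radius $|w|$ centered within $\Lambda|w|$ of $0$, more than half of the sites $u$ have $T^ux\in G$.

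Let $x$ and $w$ be of this kind, and suppose that $\pi$ is a self-matching of $x$ with displacement $w$ and $|u_*|\le\Lambda|w|$. Put $n=\lceil|w|/\tau\rceil$. For a site $u$ within $|w|$ of $u_*$, let
\[
u_i=\Big\lfloor u+\frac in(\pi u-u)\Big\rfloor\qquad(0\le i\le n),
\]
and form the chain
\[
u_0,\dots,u_{n-1},\ \pi u_0,\dots,\pi u_{n-1},\ \dots,\ \pi^{J-1}u_0,\dots,\pi^{J-1}u_{n-1},\ \pi^Ju.
\]
By (M1), the chain stays in $\Omega$ and its ends are at least $J|w|/2$ apart. Since $u_n=\pi u_0$ and $|u_{i+1}-u_i|\le2\tau$, condition (M2) shows that its steps are at most $(1+1/J)^J(2\tau+JC_1)\le9\tau$.

Call $i<n$ \emph{bad} if the inequality in (M3) fails at one of the sites $\pi^ju_i$ with $j<J$. By (M2), each map $u\mapsto\pi^ju_i$ is boundedly many-to-one, with a bound that depends only on $J$, $C_1$ and $d$. So if $\eta$ is small in terms of these, three quarters of the sites $u$ have at most $n/J$ bad indices. Choose such a site $u$ with $T^ux\in G$.

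We describe $x$ by recording
\begin{itemize}
\item the chain and the set of bad indices;
\item the atom of $\cD$ containing $T^{u_i}x$, for each $i<n$;
\item the atom of $\cD$ containing $T^{\pi^ju_i}x$, for each bad $i$ and each $j<J$.
\end{itemize}
At most $2n$ atoms are recorded. For a given long $w$, the number of possible descriptions is therefore at most
\[
\big(C(\Lambda+1)|w|\big)^d\,(C\tau)^{dJn}\,2^n\,e^{2C\tau n}\le e^{C_6|w|}.
\]
Because $J\log\tau\le\tau$, the constant $C_6$ depends only on $(T,\mu)$.

If $i$ is not bad, then $T^{\pi^ju_i}x$ is within $J\delta=r$ of $T^{u_i}x$ for all $j<J$. So the orbits of two points with the same description are within $3r$ at every site $\pi^ju_i$ with $i<n$ and $j<J$. They are then within $\delta_1$ along a nearest neighbor path from $u$ to $\pi^Ju$. By Lemma~\ref{paths}, applied after moving by $T^u$, the points with a given description form a set of measure at most $e^{-h_0J|w|/8}$.

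Now fix $J$ with $h_0J/8\ge C_6+1$. For long $w$, the points that receive a description form a set of measure at most $e^{-|w|}$. This is summable over $w\in\Z^d$, and the Borel--Cantelli lemma completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW} J. Aaronson and B. Weiss, \emph{Remarks on the tightness of cocycles}, Colloq. Math. \textbf{84/85} (2000), 363--376.

\bibitem{Au} T. Austin, \emph{Behaviour of entropy under bounded and integrable orbit equivalence}, Geom. Funct. Anal. \textbf{26} (2016), 1483--1525.

\bibitem{Be} R. M. Belinskaya, \emph{Partitions of Lebesgue space in trajectories defined by ergodic automorphisms}, Funct. Anal. Appl. \textbf{2} (1968), 190--199.

\bibitem{BHR} F. Blanchard, B. Host, and S. Ruette, \emph{Asymptotic pairs in positive-entropy systems}, Ergodic Theory Dynam. Systems \textbf{22} (2002), 671--686.

\bibitem{BK} M. Brin and A. Katok, \emph{On local entropy}, Geometric dynamics, Lecture Notes in Math., vol. 1007, Springer, 1983, pp. 30--38.

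\bibitem{dJR} A. del Junco and D. J. Rudolph, \emph{Kakutani equivalence of ergodic $\Z^n$ actions}, Ergodic Theory Dynam. Systems \textbf{4} (1984), 89--104.

\bibitem{EL} M. Einsiedler and E. Lindenstrauss, \emph{Rigidity properties for commuting automorphisms on tori and solenoids}, Ergodic Theory Dynam. Systems \textbf{42} (2022), 691--736.

\bibitem{FN} J. Feldman and D. Nadler, \emph{Reparametrization of $n$-flows of zero entropy}, Trans. Amer. Math. Soc. \textbf{256} (1979), 289--304.

\bibitem{FF} A. Fieldsteel and N. A. Friedman, \emph{Restricted orbit changes of ergodic $\Z^d$-actions to achieve mixing and completely positive entropy}, Ergodic Theory Dynam. Systems \textbf{6} (1986), 505--528.

\bibitem{Gl} E. Glasner, \emph{Ergodic theory via joinings}, Math. Surveys Monogr., vol. 101, Amer. Math. Soc., 2003.

\bibitem{Ha} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. \textbf{5} (1996), 403--415.

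\bibitem{HB} J. R. Hasfura-Buenaga, \emph{The equivalence theorem for $\Z^d$-actions of positive entropy}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 725--741.

\bibitem{JS} A. S. A. Johnson and A. A. \c Sahin, \emph{Rank one and loosely Bernoulli actions in $\Z^d$}, Ergodic Theory Dynam. Systems \textbf{18} (1998), 1159--1172.

\bibitem{KKVW} A. Kanigowski, P. Kunde, K. Vinhage, and D. Wei, \emph{Kakutani equivalence of higher rank unipotent abelian actions I}, arXiv:2611.25318.

\bibitem{Ka} A. Katok, \emph{The special representation theorem for multi-dimensional group actions}, Ast\'erisque \textbf{49} (1977), 117--140.

\bibitem{KKS} A. Katok, S. Katok, and K. Schmidt, \emph{Rigidity of measurable structure for $\Z^d$-actions by automorphisms of a torus}, Comment. Math. Helv. \textbf{77} (2002), 718--745.

\bibitem{KS1} A. Katok and R. J. Spatzier, \emph{First cohomology of Anosov actions of higher rank abelian groups and applications to rigidity}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{79} (1994), 131--156.

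\bibitem{KS2} A. Katok and R. J. Spatzier, \emph{Invariant measures for higher-rank hyperbolic abelian actions}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 751--778.

\bibitem{KiS} B. Kitchens and K. Schmidt, \emph{Isomorphism rigidity of irreducible algebraic $\Z^d$-actions}, Invent. Math. \textbf{142} (2000), 559--577.

\bibitem{LiW} D. Lind and T. Ward, \emph{Automorphisms of solenoids and $p$-adic entropy}, Ergodic Theory Dynam. Systems \textbf{8} (1988), 411--419.

\bibitem{LW} E. Lindenstrauss and D. Wei, \emph{Time change rigidity for unipotent flows}, arXiv:2502.08081.

\bibitem{Mil} J. Milnor, \emph{On the entropy geometry of cellular automata}, Complex Systems \textbf{2} (1988), 357--385.

\bibitem{Or} D. S. Ornstein, \emph{On the root problem in ergodic theory}, Proc. Sixth Berkeley Symposium, Vol. II, Univ. California Press, 1972, pp. 347--356.

\bibitem{ORW} D. S. Ornstein, D. J. Rudolph, and B. Weiss, \emph{Equivalence of measure preserving transformations}, Mem. Amer. Math. Soc. \textbf{37} (1982), no. 262.

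\bibitem{RS} E. A. Robinson, Jr. and A. A. \c Sahin, \emph{Rank one $\Z^d$ actions and directional entropy}, arXiv:0809.1626.

\bibitem{Ru} D. J. Rudolph, \emph{The second centralizer of a Bernoulli shift is just its powers}, Israel J. Math. \textbf{29} (1978), 167--178.

\end{thebibliography}
\end{document}
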